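\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\cO{\mathcal O}
\def\m{\mathfrak m}\def\p{\mathfrak p}\def\La{\Lambda}
\def\Spec{\operatorname{Spec}}\def\Hom{\operatorname{Hom}}
\def\inv{\operatorname{inv}}\def\Fil{\mathrm{Fil}}
\def\nis{\mathrm{Nis}}\def\ab{\mathrm{ab}}\def\dlog{d\log}

\begin{document}

\title{Ramified class field theory over complete local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove idelic class field theory, with arbitrary modulus and arbitrary finite coefficients, for every regular scheme proper over a complete local ring with finite residue field, in equal and in mixed characteristic.
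\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Ramified class field theory compares abelian coverings of bounded ramification with a class group built from Milnor $K$-theory. Let $A$ be a complete noetherian local ring with finite residue field $k$ of characteristic $p$. Let $X$ be a connected regular scheme of dimension $d$, proper over $A$, with closed fibre $Y$. Let $D=\sum m_vD_v$ be any effective divisor on $X$, with complement $U$. The class group is
\[
C(X,D)=H^d_Y(X_\nis,\mathcal K^M_{d,X|D}).
\]
On the Galois side, let $\Fil_DH^1(U,\Q/\Z)$ consist of the characters whose Swan conductor along each component $D_v$ is less than $m_v$, and let $\pi_1^\ab(X,D)$ be its Pontryagin dual.

We prove that for every $n>0$ the reciprocity map $\rho$ fits into an exact sequence
\[
KH_2(Y,\Z/n)\to (C(X,D)/n)^\wedge\xrightarrow{\ \rho\ }\pi_1^\ab(X,D)/n\to KH_1(Y,\Z/n)\to0. \tag{$*$}
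\]
Here $KH_a$ is Kato homology and ${}^\wedge$ is profinite completion. Theorem~\ref{main} also determines the kernel of the first map.

Kerz and Zhao \cite{KZ} treat smooth proper varieties over $k$, complete regular local rings of characteristic $p$, and regular projective schemes over discrete valuation rings. In these cases they identify $C(X,D)$ with an explicit idele class group, following \cite{Ke}. They always assume that $D$ has simple normal crossing support, and their $p$-primary results require equal characteristic. The sequence $(*)$ needs neither hypothesis, and it puts no condition on $\dim A$ or on $Y$. It includes the following situations.

\begin{itemize}
\item[(i)] $X=\Spec A$ for any complete regular local ring $A$, ramified or not. Then $\rho$ is an isomorphism. Saito \cite{S2} proved the two-dimensional case, even for normal rings. Matsumi \cite{M1} treated $\mathbb F_q[[t_1,t_2,t_3]]$, and Sato \cite{Sa} the prime-to-$p$ part in equal characteristic. A duality for certain local rings of mixed characteristic is sketched in \cite{M2}. To our knowledge, the $p$-part for general $A$ of mixed characteristic was open in all dimensions $\ge3$.
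\item[(ii)] $X$ is any regular proper model of a variety over a local field, for instance a $p$-adic field. For projective models with normal crossing reduction the outer terms of $(*)$ are homology groups of the dual complex. This supplies the $p$-primary part in mixed characteristic left open in \cite[\S4.4]{KZ}. See \cite{S1,KM} for curves, \cite{JS,Fo} for coverings unramified on the generic fibre, and \cite{Ya} for a related duality on semistable models.
\item[(iii)] $X$ is smooth and proper over $k$. This case goes back to Kato and Saito \cite{KS}. Gupta and Krishna \cite{GK} treat arbitrary divisors for the non-logarithmic variant of the class group.
\end{itemize}

Completeness of $A$, regularity of $X$ and the completion in $(*)$ are all necessary (Remark~\ref{sharp}). We do not determine the subgroup $\bigcap_n nC(X,D)$. Nor do we compare $C(X,D)$ with $SK_1$ of the generic fibre in case (ii); see \cite{Lu} for that problem.

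The method of \cite{KZ} rests on duality theorems for $(X,D)$. We instead start from a character $\chi$ of $C(X,D)$ and construct the covering in three steps.

\smallskip
{\em Step 1}: Along each prime divisor, $\chi$ has the ramification of a Galois character (Section~\ref{sec:polar}). As in \cite{KS,M1}, this comes from coherent duality. It is the only step that uses completeness of $A$.

\smallskip
{\em Step 2}: These ramification data glue to a class in $H^2_D(X,\Z/n)$. By the purity theorem of \v Cesnavi\v cius and Scholze \cite{CS}, the obstructions lie at points of codimension two. We show that they vanish by extending part of Saito's theorem to two-dimensional rings with higher local residue field (Section~\ref{sec:two}). For this we borrow the algebraization technique of Gabber \cite{GO,ILO}.

\smallskip
{\em Step 3}: Near a closed point of $X$, what remains of $\chi$ is unramified in codimension one. It then comes from the residue field, because any two arcs on a regular local scheme can be joined by a regular surface (Section~\ref{sec:unram}). Comparing the closed points along curves in $Y$ produces the Kato homology groups (Section~\ref{sec:cft}).

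\smallskip
Cohomology is \'etale unless indicated otherwise. We put $\La=\Z/n\subset\Q/\Z$ and $M^\vee=\Hom(M,\Q/\Z)$. For a field $F$ we write $H^q_n(F)=H^q(F,\Z/n(q-1))$ as in \cite{K2}. The norm residue isomorphism \cite{BK,Vo} is used freely.

\section{Higher ideles and their characters}

\subsection{Higher local fields}
Let $F$ be the fraction field of an excellent henselian discrete valuation ring $(\cO_F,\m)$ with residue field $\bar F$. Let $U^0\subset K^M_q(F)$ be the kernel of the tame symbol $\partial$; it is generated by symbols of units. For $m\ge1$ let $U^m$ be generated by $\{1+\m^m,F^\times,\dots,F^\times\}$. Then $U^0/U^1=K^M_q(\bar F)$.

The \emph{polar part} of a character of $G_F$ is its restriction to the inertia group $I$. Since $G_F\to G_{\bar F}$ splits, the group of polar parts is
\begin{equation}\label{polar}
H^1(F,\La)/H^1(\bar F,\La)=\Hom_{\rm cont}(I,\La)^{G_F}=H^2_\m(\cO_F,\La).
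\end{equation}
Kato's Swan conductor $\mathrm{sw}$ depends only on the polar part and is unchanged by unramified extensions \cite{K3}.

A finite field is called $0$-local, and $F$ is called \emph{$e$-local} if $\bar F$ is $(e-1)$-local.

\begin{theorem}[Kato; {\cite{K1}, \cite[\S3]{KS}, \cite[\S6]{K3}}]\label{kato}
An $e$-local field $F$ has cohomological dimension at most $e+1$. The iterated residue is an isomorphism $\inv\colon H^{e+1}_n(F)\to\La$, compatible with corestriction. For $\theta\in H^1(F,\Q/\Z)$ and $\alpha\in K^M_e(F)$ put $\langle\theta,\alpha\rangle=\inv(\theta\cup\alpha)$. For $e\ge1$ the following hold.
\begin{itemize}
\item[(i)] $\theta$ kills $U^0$ if and only if it is unramified, and then $\langle\theta,\alpha\rangle=\langle\bar\theta,\partial\alpha\rangle$. In particular $\theta$ is determined by $\langle\theta,-\rangle$.
\item[(ii)] For $m\ge1$, $\theta$ kills $U^m$ if and only if $\mathrm{sw}(\theta)<m$.
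\item[(iii)] A class in $\mathrm{Br}(F)[p]$ whose product with $K^M_{e-1}(F)$ vanishes is split by a tamely ramified extension.
\end{itemize}
\end{theorem}

If $F$ has characteristic $p$, then $[F:F^p]=p^e$, and we also write $\inv$ for the composite $\Omega^e_F\twoheadrightarrow H^{e+1}_p(F)\cong\Z/p$. It kills exact forms and $\Omega^e_{\cO_F}$, and it is invariant under the Cartier operator $\mathsf C$. Since it is nonzero, the pairing $\inv(\omega\wedge\xi)$ between $\Omega^i_F$ and $\Omega^{e-i}_F$ is non-degenerate.

\subsection{Chains and reciprocity systems}
A \emph{model} is a normal integral scheme $Z$ proper over $A$. We write $K$ for its function field, $e$ for its dimension and $Z_k$ for its closed fibre.

Our chains are the lifted chains of \cite{Ke}. A \emph{chain} $P=(z_0,\dots,z_s)$ and its ring $R_P$ are defined recursively: $z_0\in Z$ and $R_{(z_0)}=\cO^h_{Z,z_0}$; next, $z_{i+1}$ is a non-closed point of $\Spec R_{(z_0,\dots,z_i)}$, and $R_{(z_0,\dots,z_{i+1})}$ is the henselization at that point. The dimension of $z_i$ is that of the closure of its image in $Z$.

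A chain is \emph{maximal} if the dimensions are $0,1,\dots,e$. It is \emph{almost maximal} if exactly one dimension $i<e$ is missing and it starts in $Z_k$. In both cases $R_P$ is a field $K_P$, separable algebraic over $K$. For maximal $P$ this field is $e$-local. We write $P|Q$ if $Q$ arises from the maximal chain $P$ by deleting a point; then $K_Q\subset K_P$.

\begin{definition}
Let $M$ be a functor from separable algebraic extensions of $K$ to abelian groups. A \emph{reciprocity system} for $M$ is a family of homomorphisms $\chi_P\colon M(K_P)\to\Q/\Z$, indexed by the maximal chains and killed by a common positive integer, such that
\[
\sum_{P|Q}\chi_P(\alpha)=0
\]
for all almost maximal $Q$ and all $\alpha\in M(K_Q)$. Almost all terms are required to vanish.
\end{definition}

\begin{proposition}[{\cite[\S1.6, \S3.7]{KS}, \cite[\S1]{K2}}]\label{systems}\mbox{}
\begin{itemize}
\item[(i)] Let $\mathcal F$ be a Nisnevich sheaf on $Z$. The characters of finite order of $H^e_{Z_k}(Z_\nis,\mathcal F)$ correspond to the reciprocity systems for the generic stalk of $\mathcal F$ such that each $\chi_P$ kills the image of $\mathcal F(\cO_{K_P})$.
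\item[(ii)] The maps $\inv$ form a reciprocity system for $H^{e+1}_n$.
\end{itemize}
\end{proposition}

The arguments of \cite{KS} apply unchanged with supports. For (i), the coniveau spectral sequence presents the group as the cokernel of $\bigoplus_yH^{e-1}_y(\mathcal F)\to\bigoplus_xH^e_x(\mathcal F)$, where $y$ and $x$ run over the points of $Z_k$ of dimension one and zero. One repeats this on the punctured henselian spectra. Part (ii) is the reciprocity law of a global field if the missing dimension is $0$. Otherwise it says that Kato's sequence for a two-dimensional local ring is a complex.

\begin{definition}
An \emph{idele character} of $Z$ is a reciprocity system $\chi$ for $K^M_e$ which has a \emph{modulus}, that is, an effective Weil divisor $\sum m_vD_v$ such that $\chi_P$ kills $U^{m_v}$ whenever $P$ passes through the codimension one point $v$. It is \emph{unramified at $v$} if one can take $m_v=0$.
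\end{definition}

The sheaf $\mathcal K^M_{d,X|D}$ is the subsheaf of the direct image of $\mathcal K^M_{d,U}$ generated locally by the symbols $\{a_1,\dots,a_d\}$ with $a_1\in\ker(\cO_X^\times\to\cO_D^\times)$ and $a_i\in\cO_U^\times$. By Proposition~\ref{systems}(i), $\Hom(C(X,D),\La)$ is the group of $\La$-valued idele characters of $X$ with modulus $D$. By (ii) and Theorem~\ref{kato}, every $\theta\in H^1(K,\Q/\Z)$ defines an idele character of $Z$, again written $\theta$. This gives the map
\[
\Fil_DH^1(U,\La)\to\Hom(C(X,D),\La),
\]
whose dual is $\rho$.

Let $f\colon Z'\to Z$ be the normalization in a finite extension $K'$. Then $K_P\otimes_KK'$ is the product of the fields $K'_{P'}$ for the chains $P'$ above $P$. If $K$ has characteristic $0$, the \emph{pull-back} $(\chi_P\circ N_{K'_{P'}/K_P})$ of an idele character is again one. To see this, let $n\chi=0$, and let $\mathcal F$ be the sheaf of those elements of $K^M_e/n$ of the function field which satisfy the modulus condition at all points of codimension one. Norms preserve $U^0$, and $U^m\subset nK^M_e$ for large $m$. So the norm maps $f_*\mathcal F'$ to $\mathcal F$ for a suitable modulus on $Z'$. As $f_*$ is exact, Proposition~\ref{systems}(i) applies.

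\subsection{Passing to a prime divisor}
Let $v\in Z$ have codimension one, and let $Z_v$ be the normalization of its closure. The maximal chains $P$ through $v$ correspond to the maximal chains of the model $Z_v$, whose fields are the residue fields $\bar K_P$. The same holds for almost maximal chains.

Suppose $e\ge2$ and write $P=(z_0,\dots,z_{e-2},\p,z_e)$. Then $B=R_{(z_0,\dots,z_{e-2})}$ is normal of dimension two, and there is a reciprocity law over its primes of height one. The next lemma is a variant of \cite[\S2]{KS} and \cite[\S6]{Ke}.

\begin{lemma}\label{lift}\mbox{}
\begin{itemize}
\item[(i)] Let $e\ge2$, and let $\mathcal I\subset\cO_Z$ be a coherent ideal with $\mathcal I_v=\cO_{Z,v}$. There is a nonzero coherent ideal $\mathcal J\subset\cO_{Z_v}$ such that, for every $P$ through $v$, each $a\in\mathcal J\cO_{\bar K_P}$ has a lift $\tilde a\in\mathcal IB$ lying in all primes of $B$ above $v$ other than $\p$.
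\item[(ii)] If an idele character $\chi$ is unramified at $v$, then $\chi_P=\bar\chi_P\circ\partial$ for $P$ through $v$, where $\bar\chi$ is an idele character of $Z_v$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take the product of $\mathcal I$ and the conductor of $Z_v\to\overline{\{v\}}$. This works because normalization commutes with the ind-\'etale base change to $B$.

(ii) The reciprocity laws for $\bar\chi$ follow by lifting symbols. It remains to find a modulus, so let $e\ge2$. Let $\pi\in K$ be a uniformizer at $v$. Choose $\mathcal I$ vanishing to order at least $\max(1,m_w)$ along each $w\ne v$ occurring in the modulus or in $\operatorname{div}\pi$. Let $c$ be the valuation of $\mathcal J$ in $\bar K_P$. It depends only on a prime divisor of $Z_v$, and is zero for almost all of them.

If $c=0$, then $\mathcal IB=B$, the only prime above $v$ is $\p$, and units $b_i$ lift to units. Reciprocity for $\{\tilde b_1,\dots,\tilde b_{e-1},\pi\}$ shows that $\bar\chi_P$ kills $U^0$.

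Let $c>0$. The group $\bar K_P^\times$ is generated by elements of valuation $c$ or $c+1$. Given such $b_1,\dots,b_{e-2}$, any $x$ of valuation at least $(e-1)(c+1)$ equals $a\prod b_i$ with $a\in\mathcal J\cO_{\bar K_P}$. The symbol
\[
\{1+\tilde a\textstyle\prod\tilde b_i,\ \tilde b_1,\dots,\tilde b_{e-2},\pi\}
\]
is killed by $\chi$ at every prime of $B$ other than $\p$, hence also at $\p$. So $\bar\chi_P$ kills $U^{(e-1)(c+1)}$.
\end{proof}

\section{Two-dimensional local rings}\label{sec:two}

In this section $B$ is an excellent normal henselian local ring of dimension two, with fraction field $F$, punctured spectrum $S$ and $r$-local residue field $\kappa$. Put $q=r+2$. For a prime $\p$ of height one, the henselization $F_\p$ is $q$-local.

\subsection{Cohomology with compact support}
Let $j\colon V\hookrightarrow S$ be a dense open subscheme on which $n$ is invertible. For a locally constant sheaf $M$ of $\La$-modules on $V$ put $H^i_c(V,M)=H^i(S,j_!M(q))$, and omit $M$ if $M=\La$. There is a localization sequence
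\begin{multline}\label{loc}
H^i(F,\La(q))\to\bigoplus_{\p\notin V}H^i(F_\p,\La(q))\oplus\bigoplus_{\p\in V}H^{i-1}(k(\p),\La(q-1))\\
\to H^{i+1}_c(V)\to H^{i+1}(F,\La(q)).
\end{multline}
We use three known results.
\begin{itemize}
\item[(a)] $F$ has cohomological dimension at most $q+1$ (\cite{GO}, \cite[Exp.~XVIII$_{\rm A}$]{ILO}). Hence $H^i_c(V,M)=0$ for $i>q+2$.
\item[(b)] The cohomology of a torsion sheaf on $S$ is unchanged on passing to the completion of $B$ (Fujiwara--Gabber, \cite[Cor.~6.6.4]{Fu}).
\item[(c)] Suppose $B$ is complete of mixed characteristic. After a finite extension, $B$ is finite over $R[[t]]$ for a complete discrete valuation ring $R$, and \'etale over the generic point of the special fibre of $R[[t]]$ (Gabber, \cite[Exp.~IV, Th.~4.3.1]{ILO}).
\end{itemize}

\begin{proposition}\label{top}
If $n$ is invertible in $F$, the image of $H^{q+1}_n(F)\to\bigoplus_\p\La$ consists of all families with sum zero. Thus $H^{q+2}_c(V)=\La$.
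\end{proposition}

\begin{proof}
By \eqref{loc} and (a), the cokernel is $H_c^{q+2}(V)$. It maps onto $\La$ by reciprocity. We must show that the generators $[\p],[\p']$ attached to two primes agree.

Choose a resolution $\mathcal S\to\Spec B$ whose exceptional fibre $E$ is a curve and forms, together with the closures of $\p$ and $\p'$, a simple normal crossing divisor $\Delta$ \cite{Li}. Proper base change gives $R\Gamma(\mathcal S,j_!\La(q))=0$, so
\[
H^{q+2}_c(V)=H^{q+3}_E(\mathcal S,j_!\La(q)).
\]
Apply \eqref{loc} to $\cO^h_{\mathcal S,z}$. Each closed point $z$ on a component $T$ of $\Delta$ then gives a class $[z,T]$ in this group, and $[\p],[\p']$ are among these classes. Since $\Delta$ is connected, two relations suffice.

First let $T,T'$ cross at $z$, with equations $t_1,t_2$. The element of invariant $1$ in $H^{r+1}_n(k(z))$ is the product of a character and a symbol. Lift both to $\cO^h_{\mathcal S,z}$ and multiply by $\{t_1,t_2\}$. This gives $[z,T]=[z,T']$.

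Next let $z,z'$ lie on $T\subset E$. For a suitable finite extension $\kappa'/\kappa$, the normalization of a reduced component of $T_{\kappa'}$ is smooth and has rational points $\tilde z,\tilde z'$ above $z,z'$. Its Jacobian is divisible, so after enlarging $\kappa'$ we have $\tilde z-\tilde z'\equiv\operatorname{div}g$ modulo $n$. Let $\psi\in H^{r+1}_n(\kappa')$ have invariant $1$. The corestriction of $\psi\cup g$ to $H^q_n(k(T))$ has invariants $\pm1,\mp1$ at $z,z'$ and $0$ elsewhere. It is the residue of a class in $H^{q+1}_n(F_T)$, where $F_T$ is the henselization along $T$. The coniveau differential of that class gives $[z,T]=[z',T]$.
\end{proof}

\begin{lemma}\label{efface}
Let $B$ be complete of mixed characteristic and let $n$ be a power of $p$. There is a finite extension of $F$ such that, with $V'$ the normalization of $V$ in it, the composite
\[
H^{q+1}_c(V')\xrightarrow{\rm tr}H^{q+1}_c(V)\to H^{q+1}(V,\La(q))
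\]
is zero.
\end{lemma}

\begin{proof}
The composite factors through the one for $\Spec B[1/p]$, so we take this scheme for $V$. We may replace $B$ by a finite extension and assume that it is as in (c). The fraction field $L$ of $R$ is $(r+1)$-local, so $\operatorname{cd}L\le q$.

Choose $b\in B$ whose characteristic polynomial $f$ over $R[[t]]$ has discriminant $\delta$ prime to $p$. By Weierstrass division, $f$ is congruent modulo a high power of $t\delta$ to a monic polynomial with coefficients in $R[t]$. By Newton's lemma that polynomial has a root $b'\in B$ close to $b$, and $b'$ still generates $F$ over the fraction field of $R[[t]]$. Let $\mathcal T$ be the normalization of $\mathbb P^1_R$ in $L(t,b')$, with generic fibre $T$. By excellence, $B$ is the completed local ring of $\mathcal T$ at a closed point $y$. Fix $c\in T$ above $t=\infty$. The map $V\to T$ avoids $c$.

Choose a finite covering $T'\to T$ by a smooth connected curve such that pull-back kills $H^1(T_{\bar L},\La)$. Enlarge its field of constants so that it has a rational point $c'$ above $c$. By Poincar\'e duality the trace $H^1(T'_{\bar L},\La(q))\to H^1(T_{\bar L},\La(q))$ is zero. The Hochschild--Serre spectral sequence shows that $H^{q+1}(T',\La(q))$ is generated by the image of $H^q(L,H^1(T'_{\bar L},\La(q)))$ and the Gysin image of $H^{q-1}(c',\La(q-1))$. Hence
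\begin{equation}\label{zero}
H^{q+1}(T',\La(q))\xrightarrow{\rm tr}H^{q+1}(T,\La(q))\to H^{q+1}(V,\La(q))
\end{equation}
is zero.

Let $\mathcal T'$ be the normalization of $\mathcal T$ in $T'$. Take a point $y'$ above $y$ and put $V'=\Spec\widehat\cO_{\mathcal T',y'}[1/p]$. Let $\mathcal G$ be the extension by zero of $\La(q)$ from $T'$ to $\mathcal T'$. Proper base change gives $R\Gamma(\mathcal T',\mathcal G)=0$, so by excision and (b)
\[
H^{q+1}(\mathcal T'\setminus\{y'\},\mathcal G)\cong H^{q+1}_c(V').
\]
A class on the left vanishes on the completed local rings at the other points above $y$, where $\mathcal G$ has zero stalk. Restrict it to $T'$ and apply \eqref{zero}. The result is therefore its image under the composite in the statement, which is thus zero.
\end{proof}

\subsection{Characters with prescribed polar parts}
For $B$ complete with finite residue field, the following theorem is contained in \cite{S2}.

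\begin{theorem}\label{twodim}
Let $B$ be regular, let $\kappa$ have characteristic $p$, and let $n$ be a power of $p$. Let $\theta_\p\in H^1(F_\p,\La)$ be given for all $\p$, almost all unramified, with $\sum_\p\langle\theta_\p,\alpha\rangle=0$ for all $\alpha\in K^M_q(F)$. Then some $\theta\in H^1(F,\La)$ has the same polar part as $\theta_\p$ at every $\p$.
\end{theorem}

\begin{proof}[Proof in mixed characteristic]
Choose $V\subset\Spec B[1/p]$ on which the $\theta_\p$ are unramified. They define a character of the second term of \eqref{loc} for $i=q$, which kills the first term. Extend it to
\[
\phi\colon H^{q+1}_c(V)\to\La.
\]
Hats denote the objects attached to $\hat B$. By (b), $H^{q+1}_c(V)=H^{q+1}_c(\hat V)$. The primes outside $\hat V$ are the $\hat\p=\p\hat B$ with $\p\notin V$, because $B/\p$ is an excellent henselian domain.

We claim that for $\p\notin V$ the groups $K^M_q(F_\p)$ and $K^M_q(\hat F_{\hat\p})$ have the same image in $H^{q+1}_c(V)$. Modulo $n$, the second group is generated by symbols whose entries are a fixed uniformizer from $B$ or lie in $\hat B\setminus\hat\p$. Consider such a symbol $\{a,a_2,\dots,a_q\}$ with $a\in\hat B\setminus\hat\p$. Choose a non-unit $g\in\hat B\setminus\hat\p$ vanishing to high order at all other primes that lie outside $\hat V$ or divide some $a_i$. The ideal $(ag)+\hat\p^N$ is open, so some $a'\in B$ is congruent to $a(1+gh)$ modulo $\hat\p^N$, with $h\in\hat B$. For large $N$, replacing $a$ by $a'$ changes the symbol by $\{1+gh,a_2,\dots,a_q\}$ modulo $n$. This is a global symbol whose other components in \eqref{loc} vanish, so its class is zero. Treating the entries in turn proves the claim. The argument uses only that $B$ is normal.

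Choose a finite Galois extension $F'/F$ whose henselizations split $\theta_\p$ for all $\p\notin V$. Then $\phi\circ{\rm tr}$ kills the images of the $K^M_q(F'_{\p'})$ with $\p'\notin V'$. By the claim it kills those of the $K^M_q(\hat F'_{\hat\p'})$. These generate the kernel of $H^{q+1}_c(\hat V')\to H^{q+1}(\hat V',\La(q))$. By Lemma~\ref{efface}, $\phi$ therefore kills the traces from some finite Galois extension of $\hat F$. Let $G$ be its group, and let $W\subset\hat V$ be a dense open subscheme over which it is \'etale.

The functor $M\mapsto H^{q+2}_c(W,M)$ on finite $\La[G]$-modules is right exact by (a). By Proposition~\ref{top}, its value on $\La[G]$ is $\La$ with trivial $G$-action. So it is the functor of coinvariants. With $J$ the augmentation ideal we get an exact sequence
\[
H^{q+1}_c(W,\La[G])\xrightarrow{\rm tr}H^{q+1}_c(W)\to J_G=G^\ab/n.
\]
Thus on $H^{q+1}_c(W)$ the map $\phi$ is the boundary map followed by a character of $G^\ab/n$. In other words, it is cup product with some $\hat\theta\in H^1(G,\La)$. We fix the sign so that $\phi$ induces $\langle\hat\theta,-\rangle$ at every prime of $\hat B$.

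By Theorem~\ref{kato}(i), $\hat\theta$ is unramified on $\hat V$ and vanishes on each $\hat F'_{\hat\p'}$ with $\p'\notin V'$. So its component at $\hat\p$ is a character of
\[
\mathrm{Gal}(\hat F'_{\hat\p'}/\hat F_{\hat\p})=\mathrm{Gal}(F'_{\p'}/F_\p),
\]
and it equals $\theta_\p$ by the same theorem. Hence the polar parts of the $\theta_\p$ have sum zero in $H^2(\hat S,\La)$, which is $H^2(S,\La)$ by (b). The exact sequence $H^1(V,\La)\to\bigoplus_{\p\notin V}H^2_\p(S,\La)\to H^2(S,\La)$ provides $\theta$.
\end{proof}

\begin{proof}[Proof in equal characteristic]
The group $H^1(F,\Q_p/\Z_p)$ is divisible. Applying induction on $n$ to $(p\theta_\p)$ and subtracting a global character, we may assume that the polar parts are killed by $p$. They are then given by Artin--Schreier classes $f_\p\in F$, almost all zero, and
\begin{equation}\label{as}
\sum_\p\inv_\p(f_\p\,\dlog\alpha)=0\quad\text{if $\alpha\in K^M_q(F)$ lies in $U^0$ at every $\p$.}
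\end{equation}
We may change $(f_\p)$ by a global element, by integral elements, and by a family $(h_\p^p-h_\p)$. This affects neither \eqref{as} nor the assertion.

Let $t_1,t_2$ be regular parameters. We have
\[
\operatorname{coker}\Bigl(F\to\bigoplus_\p F/B_\p\Bigr)=H^2_\m(B)=B[1/t_1t_2]\big/\bigl(B[1/t_1]+B[1/t_2]\bigr).
\]
So we may assume that the only nonzero component is an element $f\in B[1/t_1t_2]$ at $\p=(t_1)$. Write $\hat B=\kappa[[t_1,t_2]]$, with a coefficient field containing lifts $b_1,\dots,b_r\in B$ of a $p$-basis. The class of $f$ in $H^2_\m(B)$ is a finite sum $\sum_{i,j\ge1}c_{ij}t_1^{-i}t_2^{-j}$. If it can be made zero, we are done. Otherwise make the largest occurring value of $i+j$ minimal. Then some term $g=ct_1^{-i}t_2^{-j}$ attaining this value is not a $p$-th power, so $dg\ne0$.

Take $\alpha=\{1+at_1^it_2^j,u_1,\dots,u_{q-1}\}$, with $a\in B$ and the $u_l$ among $b_1,\dots,b_r,t_1,t_2$. It lies in $U^0$ at every prime, and $\dlog\alpha$ is a regular form. The invariant at $(t_1)$ is computed by the iterated residue on $\kappa((t_2))((t_1))$. Only $g$ contributes, and after integration by parts \eqref{as} becomes
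\[
\inv(\bar a\,t_1^it_2^j\,dg\wedge\dlog u_1\wedge\dots\wedge\dlog u_{q-1})=0.
\]
But $t_1^it_2^j\,dg$ is a nonzero $\kappa$-linear combination of the $\dlog b_l$, $\dlog t_1$ and $\dlog t_2$. So the left side is nonzero for suitable $\bar a$ and $u_l$, a contradiction.
\end{proof}

\section{Polar parts of idele characters}\label{sec:polar}

We return to a model $Z$ of dimension $e$. An element of the group \eqref{polar} for the henselization $K_v$ is called the \emph{polar part of $\chi$ at $v$} if it induces $\chi_P$ on $U^0$ for every $P$ through $v$. It is unique by Theorem~\ref{kato}(i). We show that it exists.

\subsection{Differential forms and invariants}

\begin{lemma}\label{forms}
Let $K$ have characteristic $p$. Let $(\phi_P)$ be a reciprocity system for $\Omega^e$. If $e>0$, assume that there is a nonzero coherent subsheaf $\mathcal L\subset\Omega^e_K$ such that each $\phi_P$ kills $\mathcal L\cO_{K_P}$. Then there is $f\in K$ with $\phi_P(\xi)=\inv(f\xi)$ for all $P$ and $\xi$.
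\end{lemma}

\begin{proof}
By Proposition~\ref{systems}(i), the systems belonging to a given $\mathcal L$ form the group $H^e_{Z_k}(Z,\mathcal L)^\vee$. Since $k$ is finite, this is the Matlis dual. Since $A$ is complete, local duality and Grothendieck duality identify it with $\Hom(\mathcal L,\omega_Z)$, naturally in $\mathcal L$. The dualizing sheaf $\omega_Z$ is torsion free of rank one. So the union over all $\mathcal L$ is a $K$-vector space of dimension one. The system $\inv$ is a nonzero element of it, because it kills the image of the coherent sheaf $\Omega^e_Z$.
\end{proof}

\begin{proposition}\label{constant}
Every reciprocity system for $H^{e+1}_n$ on $Z$ is a multiple of $\inv$.
\end{proposition}

\begin{proof}
We may take $n$ to be a prime power. Write the system as $(c_P\inv)$ with $c_P\in\Z/n$.

Suppose that $K$ has characteristic $p$ and $p\mid n$. Restrict to $H^{e+1}_p$ and apply Lemma~\ref{forms}. It gives $f\in K$ equal to $c_P$ modulo $p$ in every $K_P$, so $c_P$ is constant modulo $p$. Subtract a constant and divide by $p$. Since $H^{e+1}_n(K_Q)\to H^{e+1}_{n/p}(K_Q)$ is surjective, we conclude by induction on $n$.

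Now let $n$ be invertible in $K$ and use induction on $e$. For $e\le1$ there is either a single chain, or $Z$ is a curve over $k$ and we use the exact sequence for the Brauer group of a global field. Let $e\ge2$. Residue maps are surjective, so the $c_P$ with $P$ through $v$ define a reciprocity system on $Z_v$. They therefore have a common value $c_v$. By Proposition~\ref{top}, $c_v=c_w$ if the closures of $v$ and $w$ share a point of codimension two.

A principal divisor in a complete local domain is connected in codimension one \cite[Exp.~XIII, Th.~2.1]{SGA2}. Applying this to the completed local rings of $Z$, we see that $c_v$ is the same for all prime divisors through a given closed point. Finally, $Z_k$ is connected, and each integral curve in it lies on a prime divisor.
\end{proof}

\subsection{The tame part}

\begin{proposition}\label{tame}
An idele character $\chi$ whose order $n$ is invertible in $k(v)$ has a polar part at $v$.
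\end{proposition}

\begin{proof}
The group $U^1$ is $n$-divisible, so $\chi|_{U^0}$ is a reciprocity system for $K^M_e/n$ on $Z_v$, which has dimension $e-1$. Compose it with the norms from the normalization of $Z_v$ in $k(v)(\mu_n)$. There $K^M_e/n=H^e_n\otimes\mu_n$, so each component is $\inv$ tensored with an element of $\Hom(\mu_n,\La)$. In particular the sums in the reciprocity laws are finite. They vanish because norms commute with base change.

By Proposition~\ref{constant} the element of $\Hom(\mu_n,\La)$ is independent of the chain. It is Galois invariant, since the family is. So it lies in $H^0(k(v),\La(-1))$, which is the group \eqref{polar}. Up to sign it induces $\chi|_{U^0}$ on norms. The norms onto $K^M_e(\bar K_P)/n$ are surjective because $\operatorname{cd}\bar K_P\le e$.
\end{proof}

\subsection{The wild part}

\begin{proposition}\label{wild}
If $k(v)$ has characteristic $p$, an idele character $\chi$ of $p$-power order has a polar part at $v$.
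\end{proposition}

\begin{proof}
All chains in this proof pass through $v$. The group $U^0/U^1=K^M_e(\bar K_P)$ is $p$-divisible, since $\Omega^e_{\bar K_P}=0$. So it suffices to match $\chi$ on $U^1$.

In characteristic $0$ we may pull back to a finite extension $K'$ with a place $v'$ tamely ramified over $v$. Indeed, after enlarging $K'$ we may assume that $K'_{v'}/K_v$ is Galois. A polar part at $v'$ is Galois invariant by uniqueness. It descends by \eqref{polar}, because the ramification index is prime to $p$. The descended class agrees with $\chi$ on $U^1$, because norms in tame extensions are surjective on principal units.

We show that $\chi-\theta$ is unramified at $v$ for some $\theta\in H^1(K,\Q_p/\Z_p)$, allowing such extensions in characteristic $0$. In that case assume that $K$ contains a primitive $p$-th root of unity $\zeta$, and put $\lambda=\zeta-1$ and $m_0=v(\lambda^p)$. In characteristic $p$ put $m_0=\infty$.

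\smallskip
\emph{The case where $p\chi$ is unramified at $v$.} Suppose that $\chi$ kills $U^{m+1}$, with $m\ge1$. By descending induction it suffices to find $\theta\in H^1(K,\Z/p)$ that agrees with $\chi$ on $U^m$. If $m>m_0$, then $U^m\subset pU^1$ and we take $\theta=0$. Otherwise let $\pi\in K$ be a uniformizer, and put $t=\pi^m$ if $m<m_0$ and $t=\lambda^p$ if $m=m_0$. By \cite[\S4]{BK} there are homomorphisms $\rho_i\colon\Omega^{e-1-i}_{\bar K_P}\to U^m/U^{m+1}$, whose images generate, given by
\begin{align*}
\rho_0(a\,\dlog b_1\cdots\dlog b_{e-1})&=\{1+t\tilde a,\tilde b_1,\dots,\tilde b_{e-1}\},\\
\rho_1(a\,\dlog b_1\cdots\dlog b_{e-2})&=\{1+t\tilde a,\tilde b_1,\dots,\tilde b_{e-2},\pi\}.
\end{align*}
The families $\chi_P\rho_i$ are reciprocity systems on $Z_v$.

Fix lifts $\tilde b_1,\dots,\tilde b_{e-1}\in K$ of a $p$-basis of $k(v)$. If $e\ge2$, apply Lemma~\ref{lift}(i) with $t\mathcal I$ of order at least $\max(1,m_w)$ along every $w\ne v$ occurring in the modulus or in the divisors of $t,\pi,\tilde b_l$. For $a\in\mathcal J\cO_{\bar K_P}$, the symbols above, with entries from the fixed $p$-basis, are killed by $\chi$ at all primes of $B$ other than $\p$. At the other primes above $v$ this is because they lie in $U^{m+1}$. Hence they are killed at $\p$ too. So Lemma~\ref{forms} applies to each coordinate of $\chi_P\rho_i$. We obtain $\omega_i\in\Omega^i_{k(v)}$, independent of $P$, with
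\[
\chi_P(\rho_i\xi)=\inv(\omega_i\wedge\xi)\qquad(i=0,1).
\]

Let $\theta_x$ be the Artin--Schreier character of $x$ in characteristic $p$, and the Kummer character of $1+\lambda^px$ in characteristic $0$. For integral $x$ it is the unramified Artin--Schreier character of $\bar x$. Write $(f)$ for the Kummer character of $f$. We use the standard identities in $\mathrm{Br}(K_P)$ (see \cite[\S\S4, 5]{BK}, \cite{K3}):
\begin{equation}\label{explicit}
\begin{aligned}
\theta_x\cup\{1+z\}&=\pm\,\theta_{xz}\cup\{x\}&&\text{if } v(x)=-m>-m_0,\ v(z)\ge m,\\
(f)\cup\{1+\lambda^pz\}&=\pm\,\theta_z\cup\{f\}&&\text{if } v(z)\ge0.
\end{aligned}
\end{equation}
They show that the characters used below kill $U^{m+1}$, and they compute the pairs $(\omega_0,\omega_1)$ of these characters.

If $p\nmid m$, the relation $\{1+t\tilde a,-t\tilde a\}=0$ shows that the image of $\rho_1$ lies in that of $\rho_0$. The character $\theta_{\tilde c/t}$ has $\omega_0=\pm mc$, so a suitable $c\in k(v)$ works.

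If $p\mid m$, then $t$ is a $p$-th power, and the same relation shows that $\chi_P\rho_i$ kills exact forms. Hence $d\omega_i=0$. There are two subcases.
\begin{itemize}
\item For $m<m_0$ we have $(1+\pi^{m/p}\tilde a)^p\equiv1+t\tilde a^p$ modulo $\pi^{m+1}$. So $\chi_P\rho_i$ kills the forms $a^p\dlog b_1\cdots$, which means $\mathsf C\omega_i=0$. Thus $\omega_0=0$ and $\omega_1$ is exact. The character $\theta_{\tilde c/t}$ has the pair $(0,\pm dc)$.
\item For $m=m_0$ we have $(1+\lambda\tilde a)^p\equiv1+t(\tilde a^p-\tilde a)$ modulo $\pi^{m+1}$, so $\mathsf C\omega_i=\omega_i$. Thus $\omega_0\in\mathbb F_p$ and $\omega_1\in\dlog k(v)^\times$. The character $(\pi^l\tilde u)$ has the pair $(\pm l,\pm\dlog u)$.
\end{itemize}
The equations for $\omega_i$ hold over $k(v)$ because they hold over its separable algebraic extension $\bar K_P$. So $\theta$ exists in every case.

\smallskip
\emph{The general case.} By induction on the order of $\chi|_{U^0}$, we may assume that $p\chi-\theta$ is unramified at $v$. It suffices to write $\theta=p\theta'$, for then the first case applies to $\chi-\theta'$. In characteristic $p$ this is always possible. In characteristic $0$ the obstruction is the cyclic algebra $\theta\cup\zeta\in\mathrm{Br}(K)[p]$, by Albert's criterion \cite{Al}. For $\beta\in K^M_{e-1}(K_P)$ the symbol $\{\zeta,\beta\}$ lies in $U^1$, so
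\[
\langle\theta,\{\zeta,\beta\}\rangle=p\,\chi_P\{\zeta,\beta\}=0.
\]
By Theorem~\ref{kato}(iii) the obstruction dies in a tame extension of $K_P$. Hence it dies in a finite extension of $K$ of the allowed kind.
\end{proof}

\begin{corollary}\label{galois}
If $\chi$ is an idele character of $p$-power order, each $\chi_P$ is induced by a character of $G_{K_P}$.
\end{corollary}

\begin{proof}
We use induction on $e$, the case $e=0$ being clear. Let $P$ pass through $v$. We first arrange that $\chi-\theta$ is unramified at $v$ for a global $\theta$. In characteristic $p$ the last proof does this. In characteristic $0$, represent the polar part over a finite extension of $K$ inside $K_v$ and pull back; this does not change $K_P$. Now apply Lemma~\ref{lift}(ii), the induction hypothesis on $Z_v$, and Theorem~\ref{kato}(i).
\end{proof}

\section{Unramified characters of regular local rings}\label{sec:unram}

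Let $R$ be an excellent regular henselian local ring of dimension $c$ with arbitrary residue field $\kappa$, and let $r\ge0$.

\subsection{Joining two arcs}
The following piece of the Gersten conjecture needs no smoothness assumption.

\begin{proposition}\label{gersten}
For $c\ge2$ the complex
\[
\bigoplus_{\dim z=2}K^M_{r+2}(k(z))\to\bigoplus_{\dim y=1}K^M_{r+1}(k(y))\to K^M_r(\kappa)\to0
\]
of $\Spec R$ is exact.
\end{proposition}

\begin{proof}
Let $M$ be the cokernel of the first map. An \emph{arc} is a finite $R$-algebra $O$ which is a discrete valuation ring. The norm gives a map $K^M_{r+1}(\operatorname{Frac}O)\to M$. Let $O_1,O_2$ be arcs with the same residue field $\kappa'$. We claim that both maps factor through the tame symbol and induce the same map $K^M_r(\kappa')\to M$.

The ring $O=O_1\times_{\kappa'}O_2$ is a finite local $R$-algebra of embedding dimension two. Write $O=R'/I$, where $(R',\m')$ is a localization of $R[x_1,\dots,x_N]$, regular of dimension $c+N$. The ideal $I$ contains $c+N-2\ge N$ elements that are linearly independent in $\m'/\m'^2$. It generates an ideal of definition in the $N$-dimensional ring $R'/\m_RR'$. By prime avoidance we can alter $N$ of the chosen elements by elements of $\m'I$ so that they form a system of parameters there.

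Let $B$ be the quotient of $R'$ by all $c+N-2$ elements. It is regular of dimension two and surjects onto $O$. It is quasi-finite over the henselian ring $R$ at its closed point, hence finite. The kernels of $B\to O_i$ are generated by elements $t_i$ with $(t_1,t_2)=\m_B$.

For units $u_l\in B$, push the boundaries of
\[
\{u_0,\dots,u_r,t_i\}\qquad\text{and}\qquad\{u_1,\dots,u_r,t_1,t_2\}
\]
forward to $\Spec R$. They vanish in $M$. The first relation gives the factorization and the second the equality, which proves the claim.

Fix a quotient $O_0$ of $R$ which is a discrete valuation ring. Every finite extension $\kappa'/\kappa$ is the residue field of an arc finite over $O_0$. So $M$ is generated by the image of $K^M_{r+1}(\operatorname{Frac}O_0)$. We obtain a surjection $K^M_r(\kappa)\to M$ which is a section of $M\to K^M_r(\kappa)$.
\end{proof}

\subsection{Purity for idele characters}
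Consider the chains of $\Spec R$ that start at the closed point. For maximal $P$ let $\partial_P\colon K^M_{r+c}(K_P)\to K^M_r(\kappa)$ be the iterated tame symbol followed by the norm.

\begin{corollary}\label{unram}
Let $\chi$ be a reciprocity system for $K^M_{r+c}$ on these chains such that every $\chi_P$ kills $U^0$. Then $\chi_P=\chi_0\circ\partial_P$ for a unique character $\chi_0$ of $K^M_r(\kappa)$.
\end{corollary}

\begin{proof}
This is clear for $c\le1$. For $c\ge2$, induction applied to $R^h_y$ gives a character $\chi_y$ of $K^M_{r+1}(k(y))$ for each point $y$ of dimension one. Let $z$ have dimension two. Regular parameters of $R_z$ define an almost maximal chain $Q=(\m_R,z,\dots)$, and the iterated tame symbol $K^M_{r+c}(K_Q)\to K^M_{r+2}(k(z))$ is surjective. The chains $P|Q$ correspond to the points of codimension one on the normalization of $\overline{\{z\}}$. So the reciprocity law for $Q$ says that $(\chi_y)$ kills the boundary of $K^M_{r+2}(k(z))$. Now apply Proposition~\ref{gersten}.
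\end{proof}

\section{Class field theory for regular schemes}\label{sec:cft}

Let $X,Y,D$ and $j\colon U\hookrightarrow X$ be as in the introduction. Proper base change gives $H^i(X,\La)=H^i(Y,\La)$, and these groups are finite.

\subsection{Kato homology}
The Kato complex of $Y$ has the term $\bigoplus_{\dim y=a}H^{a+1}_n(k(y))$ in degree $a$, and $KH_a(Y,\La)$ is its homology. Let $x$ run over the closed points of $Y$ and $\Sigma$ over the finite sets of closed points. Put
\[
\mathcal H(Y)=\varprojlim_\Sigma H^2_c(Y\setminus\Sigma,\La).
\]
Taking the limit of exact sequences of finite groups, we get an exact sequence
\begin{equation}\label{HY}
H^1(Y,\La)\to\prod_xH^1(x,\La)\to\mathcal H(Y)\to H^2(Y,\La)\to0.
\end{equation}

\begin{lemma}\label{KH}
The groups $KH_1(Y,\La)$ and $KH_2(Y,\La)$ are finite, and
\[
KH_1(Y,\La)^\vee=\ker\Bigl(H^1(Y,\La)\to\prod_xH^1(x,\La)\Bigr),\quad
KH_2(Y,\La)^\vee=\ker\Bigl(\mathcal H(Y)\to\prod_T\mathcal H(T)\Bigr),
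\]
where $T$ runs over the integral closed curves in $Y$.
\end{lemma}

\begin{proof}
Consider the homology theory $H_a(-)=H^{a+1}_c(-,\La)^\vee$ on separated $k$-schemes of finite type. By duality over $k$, its niveau spectral sequence has $E^1_{a,b}=0$ for $b<-1$, and the row $b=-1$ is the Kato complex up to sign \cite{JS,JSS}. Hence $KH_1$ is the cokernel of $\bigoplus_xH_0(x)\to H_0(Y)$. Omitting the column $a=0$ gives a spectral sequence converging to $\varinjlim H_*(Y\setminus\Sigma)$, and an exact sequence
\[
\bigoplus_T\varinjlim H_1(T\setminus\Sigma)\to\varinjlim H_1(Y\setminus\Sigma)\to KH_2(Y,\La)\to0.
\]
Dualizing gives both formulas. Finally $H_1(Y)\to KH_2(Y,\La)\to CH_0(Y)/n$ is exact, and $CH_0(Y)$ is finitely generated \cite[\S6]{KS}.
\end{proof}

\subsection{Gluing the polar parts}
Let $z\in X$ have codimension $c>0$. The purity theorem of \cite[\S1.1]{CS} gives
\begin{equation}\label{purity}
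H^i_z(X,\La)=0\quad\text{for } i\le c.
\end{equation}
If $n$ is invertible in $k(z)$, the vanishing holds for $i<2c$, by Gabber's absolute purity theorem (ibid.). The coniveau spectral sequence and \eqref{purity} give
\begin{equation}\label{H2D}
H^2_D(X,\La)=\ker\Bigl(\bigoplus_vH^2_v(X,\La)\to\bigoplus_yH^3_y(X,\La)\Bigr),
\end{equation}
where $v,y\in D$ have codimension one and two in $X$. Let $\Fil_DH^2_D(X,\La)$ consist of the families $(s_v)$ in this group with $\mathrm{sw}(s_v)<m_v$ for all $v$.

\begin{proposition}\label{glue}
The polar parts of any $\chi\in\Hom(C(X,D),\La)$ form an element of $\Fil_DH^2_D(X,\La)$.
\end{proposition}

\begin{proof}
We may assume that $n$ is a prime power. The polar parts exist by Propositions~\ref{tame} and~\ref{wild}. By Theorem~\ref{kato} they vanish outside $D$ and satisfy the conductor bound. We must show that their image in each $H^3_y(X,\La)$ is zero. By absolute purity we may assume that $n$ is a power of $p=\operatorname{char}k(y)$.

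Choose a chain with dimensions $0,\dots,d-2$ ending above $y$, and let $B$ be its ring. By Corollary~\ref{galois}, $\chi$ gives a family $(\theta_\p)$ as in Theorem~\ref{twodim}. So the image of the polar parts in $H^3_\m(B,\La)$ vanishes. The rings $B$ and $\cO^h_{X,y}$ have the same strict henselization. By \eqref{purity} for that ring and the Hochschild--Serre spectral sequence, $H^3_y(X,\La)\to H^3_\m(B,\La)$ is injective.
\end{proof}

For $z\in X$ put $U_z=U\times_X\Spec\cO^h_{X,z}$. There is an exact sequence
\begin{equation}\label{Uz}
0\to H^1(k(z),\La)\to H^1(U_z,\La)\to H^2_D(\cO^h_{X,z},\La)\to0.
\end{equation}
Indeed, a flag of regular subschemes embeds $\cO^h_{X,z}$ in an iterated henselian valued field whose Galois group has $G_{k(z)}$ as a split quotient. So $H^2(k(z),\La)\to H^2(U_z,\La)$ is injective.

Let $L$ be the group of tuples $(s,(\theta_x))$, where $s\in\Fil_DH^2_D(X,\La)$ and $\theta_x\in H^1(U_x,\La)$ lifts $s$ for each closed point $x$. Such a tuple defines characters $\chi_P=\langle\theta_x,-\rangle$, where $x$ is the first point of $P$. They have modulus $D$ and satisfy the reciprocity laws for all chains starting at a closed point. By \eqref{H2D} and \eqref{Uz} they determine the tuple.

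\begin{corollary}\label{local}
$\Hom(C(X,D),\La)$ is the subgroup of $L$ defined by the reciprocity laws for the chains starting at generic points of curves in $Y$.
\end{corollary}

\begin{proof}
Given $\chi$, let $s$ be as in Proposition~\ref{glue}, and lift it to $\theta'_x$ by \eqref{Uz}. Corollary~\ref{unram} with $r=0$ shows that, on the chains starting at $x$, the system $\chi-\theta'_x$ comes from a character of $K^M_0(k(x))=\Z$. So it is induced by an element of $H^1(k(x),\La)$, which we add to $\theta'_x$.
\end{proof}

\subsection{Reciprocity along curves}
We have $j_*\La=\La$ and $H^2_D(X,\La)=H^0(X,R^1j_*\La)$. So the $\La$-torsors on $U$ with local class $s$ form a $\La$-gerbe $\mathfrak G_s$ on the \'etale site of $X$. Up to sign, its class is the image of $s$ in $H^2(X,\La)$. Its objects over a point $z$, or equivalently over $\cO^h_{X,z}$, are classified by the lifts of $s$ in \eqref{Uz}.

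The group $H^2_c(Y\setminus\Sigma,\La)$ classifies gerbes on $Y$ with a trivialization over $\Sigma$. The gerbe $\mathfrak G_s$ with the trivializations $\theta_x$ therefore defines a homomorphism
\[
\gamma\colon L\to\mathcal H(Y).
\]

\begin{proposition}\label{curves}
Let $T\subset Y$ be an integral closed curve with generic point $y$. An element of $L$ satisfies the reciprocity laws for all chains starting at $y$ if and only if its image in $\mathcal H(T)$ is zero.
\end{proposition}

\begin{proof}
The places $w$ of $k(y)$ correspond to the chains $(x,y')$ with $x$ closed and $y'$ above $y$. The ring $R_w$ of such a chain has residue field $k(y)_w$. We show that both conditions are equivalent to the following.
\begin{itemize}
\item[($\dagger$)] Some lift $\theta_y\in H^1(U_y,\La)$ of $s$ agrees with $\theta_x$ on $U\times_X\Spec R_w$ for every $w$.
\end{itemize}

Condition ($\dagger$) implies the reciprocity laws by Proposition~\ref{systems}(ii). Conversely, assume these laws and choose any lift $\theta'_y$ of $s$. Over $R_w$ the difference $\theta_x-\theta'_y$ is an element $\epsilon_w\in H^1(k(y)_w,\La)$. The class $\theta'_y$ extends, as a lift of $s$, to a Nisnevich neighbourhood of $y$. So almost all $\epsilon_w$ are unramified.

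Let $t_1,\dots,t_{d-1}$ be regular parameters at $y$. Apply reciprocity, for the chain they define, to $\{\tilde a,t_1,\dots,t_{d-1}\}$ with $a\in k(y)^\times$. We get $\sum_w\langle\epsilon_w,a\rangle=0$. By class field theory for the global field $k(y)$, the $\epsilon_w$ come from one $\epsilon\in H^1(k(y),\La)$. Then $\theta'_y+\epsilon$ satisfies ($\dagger$).

Let $\tilde T$ be the normalization of $T$. An object of $\mathfrak G_s$ over $k(y)$ spreads out to an open subset of $\tilde T$. Under ($\dagger$) it glues with the objects $\theta_x$ over the henselian local rings at the remaining points. Moreover $H^1(k(w),\La)\to H^1(k(y)_w,\La)$ is injective. So ($\dagger$) says that $\mathfrak G_s|_{\tilde T}$ has a global object isomorphic to $\theta_x$ at every closed point.

For large $\Sigma$ the curve $T\setminus\Sigma$ is open in $\tilde T$. So vanishing in $\mathcal H(T)$ says that such an object exists for each finite set of closed points. The two statements are equivalent because there are only finitely many global objects up to isomorphism.
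\end{proof}

\subsection{Class field theory via ideles}

\begin{theorem}\label{main}
Let $A$ be a complete noetherian local ring with finite residue field. Let $X$ be a connected regular scheme proper over $A$, with closed fibre $Y$, and let $D$ be an effective divisor on $X$ with complement $U$. For every $n>0$ and $\La=\Z/n$ there is an exact sequence
\begin{multline*}
0\to KH_1(Y,\La)^\vee\to\Fil_DH^1(U,\La)\to\Hom(C(X,D),\La)\\
\to KH_2(Y,\La)^\vee\to\operatorname{coker}\bigl(\Fil_DH^2_D(X,\La)\to H^2(X,\La)\bigr).
\end{multline*}
In particular the sequence $(*)$ is exact.
\end{theorem}

\begin{proof}
Consider the maps $\Fil_DH^1(U,\La)\to L\xrightarrow{\gamma}\mathcal H(Y)$. The kernel of the first consists of the classes in $H^1(X,\La)$ that vanish at all closed points. By Lemma~\ref{KH} it is $KH_1(Y,\La)^\vee$.

By proper base change, a tuple lies in $\ker\gamma$ if and only if for each $\Sigma$ some lift of $s$ to $H^1(U,\La)$ induces $\theta_x$ for all $x\in\Sigma$. There are only finitely many lifts, so one of them works for all $\Sigma$. This gives exactness at $L$.

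The group $L$ is an extension of $\Fil_DH^2_D(X,\La)$ by $\prod_xH^1(x,\La)$. Comparison with \eqref{HY} identifies the cokernel of $\gamma$ with the last term in the statement.

Finally, Corollary~\ref{local}, Proposition~\ref{curves} and Lemma~\ref{KH} give
\[
\Hom(C(X,D),\La)=\gamma^{-1}\bigl(KH_2(Y,\La)^\vee\bigr).
\]
This proves exactness. The sequence $(*)$ follows by Pontryagin duality, since the Kato homology groups are finite.
\end{proof}

\begin{corollary}
Let $A$ be a complete regular local ring with finite residue field and fraction field $K$, and put $X=\Spec A$. Then $C(X,D)^\wedge\cong\pi_1^\ab(X,D)$ for every effective divisor $D$, and
\[
\varprojlim_DC(X,D)^\wedge\cong\mathrm{Gal}(K^\ab/K).
\]
\end{corollary}

\begin{proof}
Here $Y$ is a point, so $KH_1=KH_2=0$.
\end{proof}

\begin{corollary}
Suppose that $Y_{\rm red}$ is a projective simple normal crossing variety with dual complex $\Gamma$. For every $D$ and $n$ there is an exact sequence
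\[
H_2(\Gamma,\Z/n)\to(C(X,D)/n)^\wedge\to\pi_1^\ab(X,D)/n\to H_1(\Gamma,\Z/n)\to0.
\]
If $Y_{\rm red}$ is smooth, then $C(X,D)^\wedge\cong\pi_1^\ab(X,D)$.
\end{corollary}

\begin{proof}
We have $KH_a(Y,\Z/n)=H_a(\Gamma,\Z/n)$ for $a\le2$ by \cite[Th.~3.9]{JS}.
\end{proof}

\begin{remark}\label{sharp}\rm
(i) The completion in $(*)$ is needed. Take $X=\Spec k[[t_1,t_2]]$ and $D=2\operatorname{div}(t_1)$. The Artin--Schreier classes of $t_1^{-1}t_2^i$, $i\ge0$, give infinitely many characters of $C(X,D)/p$. An infinite $\mathbb F_p$-vector space differs from its profinite completion. So $C(X,D)/p\to\pi_1^\ab(X,D)/p$ is injective with dense image, but not surjective. The $p$-primary statements of \cite[\S\S3, 4]{KZ} should be read with this completion when $\pi_1^\ab(X,D)$ denotes the profinite group.

(ii) It is not enough for $A$ to be excellent and henselian. Take the henselization of $k[t_1,t_2]$ at the origin, with the same $D$. The same classes show that $C(X,D)/p$ is infinite, so its dual is uncountable. But $H^1(U,\Z/p)$ is countable.

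(iii) It is not enough for $X$ to be normal. A complete normal local ring of dimension two whose resolution graph contains a loop has nontrivial abelian coverings of its punctured spectrum that split at every prime of height one \cite{S2}, although $KH_1(Y,\Z/n)=0$.
\end{remark}

\end{document}
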